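\documentclass[12pt]{article}

\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{A classification of the relative deformation spaces that are locally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient topological condition for the relative deformation space of a pared 3-manifold to be locally connected, and we show that the space is then a manifold with boundary. The condition accounts for the examples of Bromberg and Magid and settles Bromberg's conjecture for surfaces with boundary.
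\end{abstract}

\section{Introduction}

The first deformation space of Kleinian groups shown not to be locally connected was the space of punctured torus groups, by Bromberg \cite{B}. Magid \cite{Mag1} deduced the same conclusion for pared manifolds obtained by attaching a thickened punctured torus along an annulus or a disk, and he later proved it for closed surface groups \cite{Mag2}. In this paper we decide the question for every pared manifold.

Let $(M,P)$ be a pared 3-manifold with nonabelian fundamental group. The relative deformation space $AH(M,P)$ consists of the conjugacy classes of discrete, faithful representations of $\pi_1(M)$ in $PSL(2,\C)$ that are parabolic on $P$, with the algebraic topology. We call the components of the closure of $\partial M-P$ the \emph{free sides}. A free side of genus $g$ with $n$ boundary curves has \emph{complexity} $3g-3+n$. Thus pairs of pants have complexity zero, and one-holed tori and four-holed spheres have complexity one. The sum $d$ of the complexities is the complex dimension of the interior of $AH(M,P)$.

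Components of the interior can have intersecting closures \cite{AC}, \cite{ACM}, and a component can self-bump \cite{McM}, \cite{BH}. These phenomena, like the examples above, come from essential annuli. Bromberg conjectured that $AH(S\times I,\partial S\times I)$ is not locally connected for surfaces $S$ with boundary. He suggested that the same might hold for pared manifolds containing an essential annulus, and also for acylindrical manifolds \cite[Section 5]{B}. In the other direction, Minsky \cite{Min} proved that the Bers and Maskit slices of the punctured torus are bounded by Jordan curves, and Ohshika and Miyachi \cite{OM} proved this for the Riley slice. All of these have dimension one. Local connectivity at large classes of points in higher dimensions was established in \cite{BBCM1}. Our main result is the following.

\begin{thm}\label{main}
Let $(M,P)$ be a pared 3-manifold with nonabelian fundamental group. Then $AH(M,P)$ fails to be locally connected if and only if some pared manifold $(M',P')$ that is pared homotopy equivalent to $(M,P)$ satisfies one of the following.
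\begin{enumerate}
\item[(a)] It has a free side of complexity at least two.
\item[(b)] It contains a primitive essential annulus, disjoint from $P'$, whose core is not homotopic into $P'$.
\end{enumerate}
In all other cases $AH(M,P)$ is a topological manifold with boundary.
\end{thm}

The free sides are allowed to be compressible. The manifolds in both theorems of \cite{Mag1} have a free side containing a one-holed torus with non-peripheral boundary, so they satisfy (a), as do those of \cite{Mag2}. Bromberg's example satisfies (b). Applying the theorem to products proves \cite[Conjecture 5.1]{B}.

\begin{cor}
Let $S$ be a compact orientable surface with $\chi(S)<0$. Unless $S$ is a pair of pants, $AH(S\times I,\partial S\times I)$ is not locally connected.
\end{cor}

The locally connected spaces can be described completely.

\begin{thm}\label{second}
Suppose that no pared manifold that is pared homotopy equivalent to $(M,P)$ satisfies (a) or (b). If a free side is compressible, then $AH(M,P)$ is the closure of the Riley slice. Otherwise $AH(M,P)$ is the topological disjoint union of the closures of the components of its interior. The end invariants identify each closure homeomorphically with a product of $d$ closed disks, each with at most two boundary points removed.
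\end{thm}

A pared homotopy equivalence from an acylindrical pared manifold is homotopic to a homeomorphism \cite{Joh}, and in this case no points are removed from the disks (see Lemma \ref{bad}).

\begin{cor}
If $(M,P)$ is acylindrical, then $AH(M,P)$ is locally connected if and only if every free side has complexity at most one. Its components are then closed balls of real dimension $2d$.
\end{cor}

Such balls occur for every $d\geq 1$. Remove $d$ open balls from $S^3$ and choose a system of arcs with four endpoints on each boundary sphere. By a theorem of Myers \cite{Myers} the arcs can be chosen so that their exterior is irreducible, atoroidal and acylindrical, with incompressible boundary. We take $P$ to be the annuli around the arcs. Also, an arbitrary essential annulus does not suffice in (b), as the twisted $I$-bundle over the two-holed projective plane shows.

Here is the plan of the proof. Following Bromberg, we adjoin to a representation $\sigma$ with an extra cusp a second parabolic $z\mapsto z+w$ at that cusp. We then look for a loop in the $w$-plane that surrounds a discrete, faithful parameter and contains none. Section \ref{detect} shows that such a loop obstructs local connectivity at $\sigma$. As in \cite{Mag2}, nearby representations are separated by the complex length of a short curve. The loop is built in Section \ref{construct} from arcs on which certain elements are elliptic. Each cusp is the endpoint of such an arc. Whenever the traces of two cusps both vary with $w$, we use Dehn filling and a calculation in the Maskit slice (Section \ref{torus}) to make two arcs cross and enclose a region. Conditions (a) and (b) each supply two such cusps, the second through the wrapping construction of Anderson and Canary \cite{AC}. Theorem \ref{second} is proved in Section \ref{connected}. There we show that the cluster set of the Ahlfors--Bers map at a boundary point is both connected and countable.

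\section{Background and Definitions}

\subsection{Deformation Spaces}
We use \cite{CM} as a general reference. A pared manifold is a compact, oriented, irreducible 3-manifold $M$ with a union $P\subset\partial M$ of disjoint incompressible annuli and tori, subject to two conditions. Every noncyclic abelian subgroup of $\pi_1(M)$ is conjugate into a component of $P$, and every $\pi_1$-injective map of an annulus with boundary in $P$ is homotopic into $P$ as a map of pairs. A properly embedded annulus is \emph{essential} if it is incompressible and not properly homotopic into $\partial M$. It is \emph{primitive} if its group is maximal abelian in $\pi_1(M)$. We write $\partial_0M$ for the union of the free sides.

Both $AH(M,P)$ and $d=-3\chi(M)-\#\{\text{annuli of }P\}$ depend only on the pared homotopy type. Near $AH(M,P)$ the relative character variety is a complex manifold of dimension $d$ \cite[Theorem 8.44]{Kap}. The interior $MP(M,P)$ of $AH(M,P)$ consists of the geometrically finite representations with no extra parabolics. It has one component for each oriented, marked pared homeomorphism type in the pared homotopy type of $(M,P)$. When the free sides are incompressible, the Ahlfors--Bers map parameterizes a component by the product of their Teichm\"uller spaces.

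Each $\rho\in AH(M,P)$ has a relative compact core $(N,Q)$, where $Q$ records all the cusps. If $P_N\subset Q$ is the part corresponding to $P$, then $(N,P_N)$ is pared homotopy equivalent to $(M,P)$.

We call a representation \emph{forbidden} if it is not both discrete and faithful. By J\o rgensen's inequality \cite{Jor}, if discrete, faithful representations $\rho_n$ converge, then some neighborhood of the identity meets all their images trivially. In particular, being forbidden is an open condition. We use the notation
\[
T_w(z)=z+w,\qquad t_g(\rho)=\tr^2\rho(g)-4,\qquad F(u)=-4\sin^2(\pi/u).
\]
An isometry of complex length $2\pi i/u$ has $t=F(u)$. If $t_g(\rho)\in[-4,0)$, then $\rho(g)$ is elliptic and $\rho$ is forbidden. For integers $n\to\pm\infty$ and bounded $u$,
\begin{equation}\label{F}
\begin{gathered}
F(n)=-\frac{4\pi^2}{n^2}+O(n^{-4}),\qquad F'(n+u)=\frac{8\pi^2}{n^3}+O(n^{-4}),\\
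F(n+u)=F(n)+\frac{8\pi^2u}{n^3}+O(n^{-4}).
\end{gathered}
\end{equation}

\subsection{Maximal Cusps}
A \emph{maximal cusp} is a discrete, faithful, geometrically finite representation whose relative core has a nonempty collection of free sides, all of them pairs of pants. Its convex core is bounded by totally geodesic thrice-punctured spheres. (In the Fuchsian case we regard the core as a surface with two sides.) By Thurston's hyperbolization theorem, every pared manifold of this kind is the core of a maximal cusp.

A measured lamination $\lambda$ on $\partial M$ is \emph{doubly incompressible} if there is $\eta>0$ with $i(\lambda,\partial E)\geq\eta$ for every essential disk, annulus or M\"obius band $E$.

\begin{thm}[Bonahon--Otal \cite{BO}, Lecuire \cite{L1}, \cite{L2}]\label{lecuire}
The doubly incompressible laminations form an open set. It contains the bending lamination of every non-Fuchsian geometrically finite structure on $M$, where rank-one cusps are given weight $\pi$. If $\lambda$ is doubly incompressible and $\pi_1(M)$ has a nontrivial, small, minimal action on an $\R$-tree, then some component of $\lambda$ is realized in the tree.
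\end{thm}

The last assertion is \cite[Proposition 6.1]{L2}. Here ``realized'' means that some equivariant map to the tree sends the lifted leaves monotonically onto geodesic lines.

\begin{lem}\label{extend}
If $\partial_0M\neq\emptyset$, then one can add annuli to $P$ to obtain a pared manifold $(M,Q)$ whose free sides are pairs of pants.
\end{lem}

\begin{proof}
We may assume $d>0$, so that $(M,P)$ has a non-Fuchsian geometrically finite structure. Approximate the part of its bending lamination in $\partial_0M$ by a weighted multicurve. By Theorem \ref{lecuire} we obtain a doubly incompressible multicurve containing the cores of the annuli of $P$. Complete it to a pants decomposition, and let $Q$ consist of annuli around these curves together with the tori. No essential disk or annulus has its boundary in $Q$. By the loop and annulus theorems, $(M,Q)$ is pared.
\end{proof}

The next lemma is well known; compare \cite{CS}.

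\begin{lem}\label{coords}
Let $\beta_1,\dots,\beta_k$ be some of the rank-one cusps of a maximal cusp $x$, and let $X$ be the relative character variety in which all the other cusps of $x$ are parabolic. Then $t_{\beta_1},\dots,t_{\beta_k}$ are local coordinates on $X$ at $x$.
\end{lem}

\begin{proof}
The double of the convex core has finite volume. Its small deformations are parameterized holomorphically by the values of $t$ on one curve in each cusp \cite{Th}, \cite[Appendix B]{BP}. Deform only the cusps containing the $\beta_j$ and restrict to one half. This gives a holomorphic right inverse to $(t_{\beta_1},\dots,t_{\beta_k})$. Since $X$ is smooth of dimension $k$ at $x$, the lemma follows.
\end{proof}

\subsection{Drilling, Filling, and Twisting}
For elements $\beta_1,\dots,\beta_k$ of a group $G$, put
\[
G[\beta_1,\dots,\beta_k]=\langle G,c_1,\dots,c_k\mid [\beta_j,c_j]=1\rangle .
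\]
For $n\in\Z^k$ let $r_n$ be the retraction onto $G$ given by $c_j\mapsto\beta_j^{-n_j}$. If $G=\pi_1(N)$ and the $\beta_j$ are disjoint simple curves in $\partial N$, this is the group of the manifold obtained by pushing the $\beta_j$ into $N$ and removing them.

\begin{lem}\label{drill}
Let $\rho$ be a maximal cusp of $G$ with core $(N,Q)$, and let $\beta_1,\dots,\beta_k$ be the cores of some annuli of $Q$. Let $Y\subset\partial N$ be the union of these annuli and the adjacent free sides. Let $B'$ be a pants decomposition of $Y$ containing none of the $\beta_j$. Then $\rho$ extends to a maximal cusp of $G[\beta_1,\dots,\beta_k]$ whose cusps are the groups $\langle\beta_j,c_j\rangle$, the curves of $B'$, and the remaining cusps of $\rho$. The extension is faithful on the group of each component of $Y$, viewed in the boundary of the drilled manifold.
\end{lem}

\begin{proof}
Pare $Y\times I$ along $\partial Y\times I$, the curves $\beta_j\times\{0\}$, and $B'\times\{1\}$. Each component is the core of a maximal cusp. Glue their convex cores to that of $\rho$ along the thrice-punctured spheres in $Y\times\{0\}$. The result has finite volume and totally geodesic boundary, and it is homeomorphic to the drilled manifold with the stated cusps. The gluing surfaces are incompressible, which gives the last assertion.
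\end{proof}

We call this extension a \emph{drilling} of $\rho$. The next statement is Thurston's Dehn filling theorem \cite{Th}, \cite[Appendix B]{BP}, applied to the double of the convex core with mirror-image slopes in the two halves. The reflection survives as an isometry, so each filled half has totally geodesic boundary.

\begin{thm}\label{fill}
Let $\hat\rho$ be a maximal cusp of $G[\beta_1,\dots,\beta_k]$ in which the $\langle\beta_j,c_j\rangle$ are distinct cusps, with $(\hat\rho(\beta_j),\hat\rho(c_j))$ conjugate to $(T_1,T_{w_j})$. When all $|n_j|$ are large, there is a maximal cusp $\rho_n$ of $G$ whose cusps are the $r_n$-images of the other cusps of $\hat\rho$. As $\min|n_j|\to\infty$,
\[
\rho_n\circ r_n\to\hat\rho\qquad\text{and}\qquad t_{\beta_j}(\rho_n)=F(n_j+w_j+o(1)).
\]
\end{thm}

The last formula restates the filling equation $\ell(c_j)+n_j\ell(\beta_j)=2\pi i$ for complex lengths, together with $\ell(c_j)/\ell(\beta_j)\to w_j$. Note that $w_j\notin\R$.

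Suppose a group splits over $\langle\gamma\rangle$ and $\rho(\gamma)=T_1$. To \emph{twist} $\rho$ by $s\in\C$ is to conjugate one factor by $T_s$, or to multiply the stable letter by $T_s$. In a drilled manifold, $c_j$ is the stable letter of the annulus joining $\beta_j\subset Y$ to the new torus. So if $\hat\rho(\beta_j)=T_1$, multiplying $\hat\rho(c_j)$ by $T_s$ twists the restriction to $Y$ along $\beta_j$.

\begin{lem}\label{twist}
Let $\gamma,\beta$ be simple closed curves on a hyperbolic surface $Y$ with $i(\gamma,\beta)>0$. Let $\rho$ be a representation of $\pi_1(Y)$ with $\rho(\gamma)=T_1$ that is faithful on each component of $Y-\gamma$. Then $t_\beta$ is a nonconstant polynomial in the twist parameter along $\gamma$.
\end{lem}

\begin{proof}
Let $k=i(\gamma,\beta)$. One period of the axis of $\beta$ crosses $k$ lifts of $\gamma$. Let $v_1,\dots,v_k\in\C^2$ span the fixed lines of the corresponding parabolics. The next lift has fixed line $v_{k+1}=\rho(\beta)v_1$. The twisted image of $\beta$ is conjugate to $(I+sN_1)\cdots(I+sN_k)\rho(\beta)$, where $N_l$ is nilpotent with kernel and image $\C v_l$. The coefficient of $s^k$ in its trace is a nonzero multiple of $\prod_l\det(v_l,v_{l+1})$. Consecutive lifts bound a common complementary region. Their parabolics therefore do not commute, and each factor is nonzero.
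\end{proof}

\section{The Punctured Torus and the Four-Punctured Sphere}\label{torus}

Let $S$ have complexity one. We identify its Teichm\"uller space with the upper half plane and its projective laminations with $\R\cup\{\infty\}$. The rational points, or \emph{slopes}, are the non-peripheral simple closed curves.

The groups of the two surfaces of complexity one are normal subgroups of finite index in the group of the $(2,2,2,\infty)$-orbifold. A Kleinian surface group of either type extends to the orbifold group, and so determines one of the other type \cite[Chapter 2]{ASWY}. A slope on the sphere is the square of the same slope on the torus. Twists along a slope correspond, since both are induced by twisting the orbifold. A representation of the orbifold group is discrete and faithful on one subgroup exactly when it is so on the other. We can therefore do our calculations on the torus.

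The Maskit family of representations of the punctured torus group $\langle a,b\rangle$ is
\begin{equation}\label{maskit}
a\mapsto\begin{pmatrix} i\mu&i\\ i&0\end{pmatrix},\qquad b\mapsto\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad \mu\in\C .
\end{equation}
It contains every Kleinian punctured torus group in which $b$ is parabolic, and all real $\mu$ are forbidden \cite{KS}. If the conformal structure on the punctured torus end tends to the slope of $b$, then $\mu\to\infty$ \cite[Section 12]{Min}.

We will use the following connected set, which is three sides of a rectangle together with a half-open segment up the middle:
\[
\mathcal E=[-1,1]\ \cup\ \bigl(\pm1+i[0,\sqrt3]\bigr)\ \cup\ i[0,\sqrt3).
\]

\begin{lem}\label{box}
Let $\rho$ be a maximal cusp of $G$ with a rank-one cusp $\beta$, normalized so that $\rho(\beta)=T_1$. Let $\rho_u$ be the extension to $G[\beta]$ sending the new generator to $T_u$. There are a curve $\beta'$ and a coordinate $\zeta=\kappa u+\kappa'$, with $\kappa$ real and nonzero, such that:
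\begin{enumerate}
\item[(i)] at $\zeta=i\sqrt3$, $\rho_u$ is a drilling of $\rho$ with $B'=\{\beta'\}$;
\item[(ii)] $t_{\beta'}(\rho_u)$ has a simple zero there with purely imaginary derivative, and is negative at $\zeta=iy$ for $y$ slightly less than $\sqrt3$;
\item[(iii)] $\rho_u$ is forbidden for all $\zeta\in\mathcal E$.
\end{enumerate}
\end{lem}

\begin{proof}
The surface $Y$ of Lemma \ref{drill} has complexity one. Mark it so that $\beta$ has the slope of $b$, and drill with $\beta'$ the slope of $ab^{-1}a$. Varying $u$ twists along $\beta$. So the restriction to $Y$ runs through the family (\ref{maskit}), with $d\mu/du=\pm2$ for the torus and $\pm4$ for the sphere. With $\zeta=\mu-1$,
\[
\tr a=i(\zeta+1),\qquad \tr b^{-1}a=i(\zeta-1),\qquad W:=\tr ab^{-1}a=-\zeta^2-1 .
\]
At every nonreal point of $\mathcal E\cup-\mathcal E$ one of these traces lies in $(-2,2)$. Hence all of $\mathcal E\cup-\mathcal E$ is forbidden. At the drilling $W=\pm2$ and $\zeta\notin\R$, so $\zeta=\pm i\sqrt3$. Replacing $\zeta$ by $-\zeta$ if necessary gives (i) and (iii). Finally, $t_{\beta'}$ is $W^2-4$ for the torus and $W^2(W^2-4)$ for the sphere, which gives (ii).
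\end{proof}

\section{A Criterion for the Failure of Local Connectivity}\label{detect}

Let $\sigma$ be a discrete, faithful representation of a group $G$ with $\sigma(\gamma)=T_1$. For $w\in\C$ let $\sigma_w$ be the extension to $G[\gamma]$ with $\sigma_w(c)=T_w$. Observe that $\sigma_{-n}=\sigma\circ r_n$.

\begin{lem}\label{limit}
Suppose that $\sigma_{w_0}$ is faithful for some $w_0$. Let $\eta_k\to\sigma$ be representations with $t_\gamma(\eta_k)=F(n_k+w_k)$, where $n_k\in\Z$, $|n_k|\to\infty$ and $w_k\to w$. Then $\eta_k\circ r_{n_k}\to\sigma_w$. If $\sigma_w$ is forbidden, then so is $\eta_k$ for all large $k$.
\end{lem}

\begin{proof}
Write $\eta_k(\gamma)=\exp X_k$ with $X_k\to\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ in $\mathfrak{sl}(2,\C)$. The eigenvalues of $X_k$ are $\pm\pi i/(n_k+w_k)$, so $\exp((n_k+w_k)X_k)$ is trivial in $PSL(2,\C)$. Thus $\eta_k(\gamma)^{-n_k}=\exp(w_kX_k)\to T_w$, which is the first claim.

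Let $g\neq1$ in $G[\gamma]$. The entries of $\sigma_z(g)$ are polynomials in $z$, and $\sigma_{w_0}(g)\neq1$. Hence $\sigma_z(g)=1$ for only finitely many $z$, and $r_{n_k}(g)\neq1$ for large $k$. If infinitely many $\eta_k$ are discrete and faithful, it follows that $\sigma_w(g)$ lies outside a neighborhood of the identity that is independent of $g$. Then $\sigma_w$ is discrete and faithful.
\end{proof}

A \emph{fence} for $\sigma_{w_0}$ is a loop $J$ in $\C-\{w_0\}$, with nonzero winding number about $w_0$, such that $\sigma_w$ is forbidden for every $w\in J$.

\begin{lem}\label{criterion}
Let $G=\pi_1(M)$. Suppose $\sigma_{w_0}$ is a maximal cusp of $G[\gamma]$ in which $\langle\gamma,c\rangle$ and the components of $P$ are distinct cusps. If $\sigma_{w_0}$ has a fence, then $AH(M,P)$ is not locally connected at $\sigma$.
\end{lem}

\begin{proof}
Let $J$ be the fence. Theorem \ref{fill} gives $\rho_n\in AH(M,P)$ with $\rho_n\to\sigma$ and $t_\gamma(\rho_n)=F(n+w_n)$, where $w_n\to w_0$ as $n\to+\infty$. By Lemma \ref{limit} and the compactness of $J$, there is a neighborhood $U$ of $\sigma$ in $AH(M,P)$ such that $t_\gamma(U)$ misses the loop $F(n+J)$ for all large $n$.

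The function $F$ is univalent and nowhere zero on $\{\re u>2\}$. So for large $n$ the loop $F(n+J)$ has nonzero winding number about $t_\gamma(\rho_n)$, and winding number zero about $t_\gamma(\sigma)=0$. Hence no connected subset of $U$ contains both $\rho_n$ and $\sigma$. Since $\rho_n\to\sigma$, there is no connected neighborhood of $\sigma$ in $U$.
\end{proof}

\section{Constructing Points where Local Connectivity Fails}\label{construct}

Let $G=\pi_1(M)$ and $\gamma\in G$. If $x=\sigma_w$ is a representation of $G[\gamma]$ with $x(\gamma)=T_1$, write $x^s=\sigma_{w+s}$. This formula makes sense whether or not $\sigma$ is discrete. Both cases of Theorem \ref{main} will follow from one proposition.

\begin{prop}\label{key}
Let $x$ be a maximal cusp of $G[\gamma]$ whose cusps are $\langle\gamma,c\rangle$, a family $\mathcal P$ of subgroups of $G$ that includes the groups of the components of $P$, and two further rank-one cusps $\beta_1,\beta_2$. Suppose that neither $t_{\beta_1}(x^s)$ nor $t_{\beta_2}(x^s)$ is constant in $s$. Then $AH(M,P)$ is not locally connected.
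\end{prop}

Let $X$ be the relative character variety of $G[\gamma]$ in which $\langle\gamma,c\rangle$ and $\mathcal P$ are parabolic. We keep only the representations that are irreducible on $G$ and nontrivial on $\gamma$. Then $y\mapsto y^s$ is a holomorphic flow on $X$, and its vector field $Z$ has no zeros because $Zw=1$. By Lemma \ref{criterion}, it is enough to find a maximal cusp in $X$ with a fence.

Each maximal cusp $x\in X$ that we consider has two cusps besides $\langle\gamma,c\rangle$ and $\mathcal P$. We denote them by $\beta_1,\beta_2$ and put $t_j=t_{\beta_j}$. These are local coordinates at $x$ by Lemma \ref{coords}. Let $a_j=Zt_j(x)$. If $a_j\neq0$, the small $s$ with $t_j(x^s)<0$ form an arc $e_j$ issuing from $0$. It lies in the open set
\[
\mathcal F(x)=\{s\in\C: x^s\text{ is forbidden}\}.
\]
We say that $x$ has a \emph{wedge} if $a_1a_2\neq0$, $a_1/a_2\notin\R$, and $e_1$ and $e_2$ lie in the same component of $\mathcal F(x)$. We first show that the two arcs of a wedge can be made to cross.

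\begin{lem}\label{cross}
If $x$ has a wedge, then some maximal cusp in $X$ has a fence.
\end{lem}

\begin{proof}
For $y$ near $x$ and $s$ near $0$, put
\[
h_y(s)=\bigl(\im t_1(y^s),\ \im t_2(y^s)\bigr)\in\R^2 .
\]
Since $a_1/a_2\notin\R$, the map $h_x$ is a local diffeomorphism at $0$. So for $y$ near $x$ the map $h_y$ has a local inverse $g_y$, defined on a fixed closed square about the origin and depending smoothly on $y$. The function $t_j(y^{g_y(\cdot)})$ is real on the axis where the $j$th coordinate vanishes. Let $V_j$ be the closed half of this axis that $g_x$ maps into $e_j\cup\{0\}$, and let $V=V_1\cup V_2$. After shrinking the square, this function is greater than $-4$ and strictly decreasing outward along $V_j$, for all $y$ near $x$.

Join the two endpoints of $g_x(V)$ by a path $K$ in $\mathcal F(x)$, forming a loop $J$. Since $0\notin K$, there is a closed disk $\Delta$ about the origin with $g_x(\Delta)\cap K=\emptyset$. The winding numbers of $J$ on the two components of $g_x(\Delta-V)$ differ by one. Choose an open quadrant $R$ such that the winding number on $g_x(R\cap\Delta)$ is nonzero.

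Drill $x$ along both $\beta_1$ and $\beta_2$, and apply Theorem \ref{fill} with $n_1=\pm n$ and $n_2=\pm n$. This gives maximal cusps $x_n\to x$ in $X$. By (\ref{F}), there are $u_1,u_2\notin\R$ with
\[
\re t_j(x_n)=-\frac{4\pi^2}{n^2}+O(n^{-3}),\qquad
\im t_j(x_n)=\frac{8\pi^2(\im u_j+o(1))}{n_j^3}.
\]
Here $t_1,t_2$ are still the coordinates at $x$. Choose the two signs so that $p_n=h_{x_n}(0)$ lies in $R$.

Since $g_{x_n}(p_n)=0$ and $p_n=O(n^{-3})$, we have $g_{x_n}(0)=O(n^{-3})$. At $s=g_{x_n}(0)$, both $t_j(x_n^s)$ are therefore real and equal to $-4\pi^2n^{-2}+O(n^{-3})$, which is negative. They decrease along the respective $V_j$, so the whole path $g_{x_n}(V)$, including its corner, lies in $\mathcal F(x_n)$.

A compact neighborhood of $K$ also lies in $\mathcal F(x_n)$ for large $n$. Joining $g_{x_n}(V)$ to $K$ by two short segments gives loops $J_n\subset\mathcal F(x_n)$ that converge uniformly to $J$. For large $n$, the connected set $g_{x_n}(R\cap\Delta)$ misses $J_n$ and contains $0$. Fix $p\in R\cap\Delta$. The winding number of $J_n$ about $0$ equals its winding number about $g_{x_n}(p)$, which eventually equals that of $J$ about $g_x(p)$. So $J_n$ gives a fence for $x_n$.
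\end{proof}

\begin{lem}\label{wedge}
Under the hypotheses of Proposition \ref{key}, some maximal cusp in $X$ has a wedge.
\end{lem}

\begin{proof}
Since $Z(x)\neq0$, we may assume $a_1\neq0$. Near $x$ the orbits of the flow are the graphs of the solutions of
\[
\frac{dt_2}{dt_1}=A(t_1,t_2),\qquad A=\frac{Zt_2}{Zt_1}.
\]
If $A(t_1,0)$ vanished identically, then $t_2$ would vanish on the orbit of $x$. Hence there are $b\neq0$ and $k\geq0$ with
\begin{equation}\label{A}
A(t_1,t_2)=b\,t_1^k(1+O(t_1))+O(t_2).
\end{equation}

Apply Lemma \ref{box} to $x$ and $\beta_1$. Let $\hat x_u$ be the resulting family of extensions, and let $u_0$ correspond to $\zeta=i\sqrt3$. Filling the new cusp of $\hat x_{u_0}$ gives maximal cusps $x_n\in X$ that converge to $x$ as $n\to\pm\infty$. Their two extra cusps are $\beta'_n=r_n(\beta')$ and $\beta_2$, and
\[
t_1(x_n)=F(n+u_n),\qquad u_n\to u_0,\qquad t_2(x_n)=0 .
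\]
Fix a large disk in the $u$-plane, containing $u_0$ and the set corresponding to $\mathcal E$. For $u$ in this disk and $|n|$ large, let $y_n(u)$ be the point of the local orbit of $x_n$ where $t_1=F(n+u)$. Then $u$ is a holomorphic coordinate on this part of the orbit, $y_n(u_n)=x_n$, and $y_n(u)\to x$ uniformly. We have the following three facts.
\begin{enumerate}
\item[(1)] If $\hat x_u$ is forbidden for all $u$ in a compact set, then so is $y_n(u)$ for all large $|n|$.
\item[(2)] $t_{\beta'_n}(y_n(u))\to t_{\beta'}(\hat x_u)$ uniformly.
\item[(3)] $t_2(y_n(u))/R_n\to b(u-u_0)$ uniformly, where $R_n=8\pi^2n^{-3}(-4\pi^2n^{-2})^k$.
\end{enumerate}
The first two follow from Lemma \ref{limit}, applied to the group $G[\gamma]$ and the element $\beta_1$. For the third, (\ref{F}) and (\ref{A}) give
\[
\frac{dt_2}{du}=bR_n(1+o(1))+O(|n|^{-3}|t_2|)
\]
along $y_n$, with $t_2=0$ at $u_n$. Gronwall's inequality gives $t_2=O(|R_n|)$, and (3) follows by integrating.

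Suppose first that $b$ is not purely imaginary. By (3), the arc from $u_n$ on which $t_2<0$ converges to the ray from $u_0$ in the direction $-\operatorname{sign}(R_n)/b$. The arc is forbidden, since $t_2\to0$. Changing the sign of $n$ reverses the ray. We choose the sign so that, in the $\zeta$-plane, the ray points horizontally or downward. It is not vertical, because $\kappa$ is real. Starting from $i\sqrt3$, it therefore reaches the bottom or one of the two sides of $\mathcal E$.

By (2) and Lemma \ref{box}(ii), an initial piece of the arc from $u_n$ on which $t_{\beta'_n}<0$ is forbidden and converges to the segment $i[\sqrt3-\delta,\sqrt3]$, for some fixed small $\delta>0$. The set $\mathcal E-i(\sqrt3-\delta,\sqrt3)$ is compact and connected. By Lemma \ref{box}(iii) and (1), it has a fixed connected neighborhood on which $y_n$ is forbidden for all large $|n|$. Both arcs enter this neighborhood, so they lie in one component of $\mathcal F(x_n)$. By (2) and (3), the derivatives of $t_2$ and $t_{\beta'_n}$ at $u_n$ are nonzero, and the argument of their ratio tends to that of $b/i$ modulo $\pi$. The ratio is thus not real for large $|n|$, and $x_n$ has a wedge.

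Now suppose that $b$ is purely imaginary. The two derivatives are still nonzero for large $|n|$, and the argument of their ratio tends to $0$ modulo $\pi$. Fix a large $n$ and begin the proof again with $(x_n,\beta'_n,\beta_2)$ in place of $(x,\beta_1,\beta_2)$. This time $k=0$ and $b$ is that ratio, so the first case applies.
\end{proof}

Lemmas \ref{wedge}, \ref{cross} and \ref{criterion} prove Proposition \ref{key}. We can now establish one direction of Theorem \ref{main}. Since $AH(M,P)$ depends only on the pared homotopy type, we may take $(M',P')=(M,P)$.

\begin{thm}\label{failure}
If $(M,P)$ satisfies (a) or (b), then $AH(M,P)$ is not locally connected.
\end{thm}

\begin{proof}
Suppose (a) holds. Extend $P$ to $Q$ by Lemma \ref{extend}, and let $\sigma$ be the maximal cusp with core $(M,Q)$. A free side of complexity at least two contains two curves $\gamma_1,\gamma_2$ of $Q-P$ that are adjacent to a common pair of pants. The surface $Y$ that they determine in Lemma \ref{drill} is connected and has complexity two. Choose a pants decomposition $\{\alpha_1,\alpha_2\}$ of $Y$ in which both curves cross $\gamma_1$, for instance by applying a high power of a pseudo-Anosov map. Let $\hat\sigma$ be the corresponding drilling, a maximal cusp of $G[\gamma_1,\gamma_2]$. By Lemma \ref{twist}, neither $t_{\alpha_j}$ is constant as the image of $c_1$ is multiplied by $T_s$.

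Fill only the cusp $\langle\gamma_2,c_2\rangle$. We obtain maximal cusps $x_n$ of $G[\gamma_1]$ whose cusps are $\langle\gamma_1,c_1\rangle$, the components of $Q$ other than $\gamma_1,\gamma_2$, and $\beta_j=r_n(\alpha_j)$. For each $s$, the representations $x_n^s\circ r_n$ converge to the result of multiplying $\hat\sigma(c_1)$ by $T_s$. So for large $n$ neither $t_{\beta_j}(x_n^s)$ is constant, and Proposition \ref{key} applies with $\gamma=\gamma_1$.

Now suppose that (a) fails and that $A$ is an annulus as in (b). Its boundary curves $\gamma_1,\gamma_2$ are slopes on free sides $S_1,S_2$ of complexity one. If $S_1=S_2$, they cobound an annulus $A'\subset S_1$. Spanning arcs of $A$ and $A'$ then form a loop that normalizes $\langle\gamma_1\rangle$. By primitivity the loop lies in $\langle\gamma_1\rangle$, so $A$ is homotopic to $A'$, which is impossible. Hence $S_1\neq S_2$.

Put $\gamma=\gamma_1$. It generates a maximal abelian subgroup that is not conjugate into $P$, so we may add an annulus around it to the paring locus. Extend further to $Q$ by Lemma \ref{extend}, and let $\sigma$ be the maximal cusp, with $\sigma(\gamma)=T_1$. The curve $\alpha_2$ of $Q$ in $S_2$ is not homotopic to $\gamma$, so it crosses $\gamma_2$. Drilling along $\gamma$ gives a maximal cusp $\sigma_{w_0}$ of $G[\gamma]$ with a new cusp $\alpha_1\subset S_1$.

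Let $\sigma(z)$ be the twist of $\sigma$ by $z$ along $A$, and define polynomials
\[
f_j(z,w)=t_{\alpha_j}(\sigma(z)_w).
\]
The pants of $S_2-\gamma_2$ are incompressible, since their boundary curves are. So Lemma \ref{twist} shows that $f_1(0,\cdot)$ and $f_2(\cdot,w_0)$ are nonconstant. A nonconstant polynomial is constant on only finitely many lines through a given point. We can therefore choose $m\in\Z$ so that neither $f_j(-ms,w_0+s)$ is constant in $s$.

The annulus $A$ splits $G$ over $\langle\gamma\rangle$. Let $\theta$ be the automorphism of $G[\gamma]$ that fixes $c$ and twists this splitting by $c$; that is, it conjugates one factor by $c$ or multiplies the stable letter by $c$. Then $\sigma(z)_w\circ\theta=\sigma(z+w)_w$. Consider the maximal cusp
\[
x=\sigma_{w_0}\circ\theta^m=\sigma(mw_0)_{w_0}.
\]
The components of $Q$ other than $\gamma$ and $\alpha_2$ miss $A$, so $\theta$ preserves their conjugacy classes. The cusps of $x$ are these, $\langle\gamma,c\rangle$, and $\beta_j=\theta^{-m}(\alpha_j)$. Finally,
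\[
x^s=\sigma(mw_0)_{w_0+s}=\sigma(-ms)_{w_0+s}\circ\theta^m ,
\]
so $t_{\beta_j}(x^s)=f_j(-ms,w_0+s)$. Proposition \ref{key} applies once more.
\end{proof}

\section{The Deformation Spaces that are Locally Connected}\label{connected}

It remains to prove Theorem \ref{second}. Throughout this section, no pared manifold in the pared homotopy type of $(M,P)$ satisfies (a) or (b). If $d=0$, then $AH(M,P)$ is discrete, so we assume $d\geq1$.

Suppose one of these pared manifolds, say $(M,P)$, has a compressible free side $S$. Since $P$ is incompressible, $S$ is a four-holed sphere, and compressing it gives two annuli with boundary in $P$. Each is homotopic into $P$. It therefore joins an annulus of $P$ to form a boundary torus of the cut manifold, whose group has cyclic image generated by the core of that annulus. By irreducibility, $M$ is a boundary connected sum of two solid tori, with a longitudinal annulus of $P$ on each. Thus $AH(M,P)$ is the space of free Kleinian groups marked by two parabolic generators. By Ohshika and Miyachi \cite{OM}, this is the closure of the Riley slice and is bounded in $\C$ by a Jordan curve. It is a punctured closed disk.

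From now on all free sides are incompressible. We state the lemmas for $(M,P)$, but they apply to every pared manifold in its pared homotopy type. Let $S_1,\dots,S_d$ be the sides of complexity one. Call a slope on $S_i$ \emph{bad} if it is homotopic into $P$ or is a proper power in $G=\pi_1(M)$, and \emph{good} otherwise.

\begin{lem}\label{bad}
Each $S_i$ has at most two bad slopes, and none if $(M,P)$ is acylindrical. Good slopes on different sides are not homotopic in $M$. Every essential annulus or M\"obius band that misses the annuli of $P$ has a bad slope in its boundary.
\end{lem}

\begin{proof}
We begin with the last claim. By the pared condition, some boundary curve is a slope. It is bad for a M\"obius band because it is a square, and for an annulus because (b) fails. If good slopes on different sides were homotopic, the annulus theorem \cite[VIII.13]{Jaco} would give an embedded essential annulus between them, which we have just excluded.

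Let $r\subset S_i$ be bad. Either $r$ commutes with an element outside $\pi_1(S_i)$, or it is homotopic to a boundary curve of $\partial_0M$. In both cases $r$ is an end of an essential singular annulus in $(M,\partial_0M)$ that is not homotopic into $\partial M$. So $(M,P)$ is not acylindrical, and $r$ is isotopic into the characteristic submanifold \cite{Jaco}, \cite{Joh}.

Two distinct slopes fill $S_i$. If both are bad, then $S_i$ is, up to isotopy, a horizontal boundary component of an essential $I$-bundle. Any other horizontal boundary component is also a whole free side, as (a) fails. The vertical annuli then have both ends parallel to $P$, and so are parallel into $P$. Hence $M$ is the $I$-bundle. It is not a product, as (b) fails. In the twisted case a bad slope is a power of an orientation-reversing element of the base, and so is preserved by the covering involution of $S_i$. This involution reverses orientation and fixes at most two slopes.
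\end{proof}

Let $\T$ be the product of the Teichm\"uller spaces of the $S_i$, and let $\overline{\T}$ be the product of their compactifications. Let $D\subset\overline{\T}$ be the set of points with no bad coordinate. Let $q:\T\to MP(M,P)$ be the Ahlfors--Bers map. We will repeatedly use Bers' inequality \cite{Bers}: the translation length of a curve under $q(\tau)$ is at most twice its length in $\tau$.

\begin{lem}\label{compact}
Let $\tau^n\in\T$ converge to $\tau\in\overline{\T}$. Then $q(\tau^n)$ has a convergent subsequence if and only if $\tau\in D$. Every rational coordinate of $\tau$ is parabolic in every limit.
\end{lem}

\begin{proof}
Suppose $q(\tau^n)\to\rho$ and $\tau_i=r$ is rational. Along a subsequence, either the length of $r$ in $\tau^n_i$ tends to zero, or there are slopes $\alpha_n\neq r$ of bounded length with $\alpha_n\to r$. In both cases there are weighted curves converging to $r$ whose lengths tend to zero. The length function is jointly continuous in the Kleinian surface group and the lamination \cite{Brock}, so $\rho(r)$ is parabolic.

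We claim that $r$ is good. If $r$ were homotopic into $P$, the restrictions to $\pi_1(S_i)$ would lie in the family (\ref{maskit}) with $\mu\to\infty$, and so would diverge. Suppose $r=\delta^p$ with $p\geq2$. A pair of pants in $S_i-r$ is sent by $\rho$ to a thrice-punctured sphere group, and $\rho(\delta)$ preserves its invariant disks without belonging to it. This is impossible, since a thrice-punctured sphere group is maximal among torsion-free Fuchsian groups. Thus $\tau\in D$.

Conversely, let $\tau\in D$, and suppose that no subsequence converges. After rescaling, a subsequence converges to a nontrivial, small, minimal action on an $\R$-tree in which the groups of $P$ have fixed points \cite{MS}. By Skora's theorem \cite{Sk}, either $\pi_1(S_i)$ fixes a point or its minimal subtree is dual to a measured lamination $\nu_i$. If $\tau_i$ is an interior point, the first case holds by Bers' inequality.

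We show that in the second case $\nu_i$ is supported on $\tau_i$, by a trace estimate of the kind used in \cite{Bow}. Suppose not. The shortest slopes $\alpha_n$ of $\tau_i^n$ converge to $\tau_i$ and have bounded traces. After passing to a subsequence, they lie in a closed interval that misses $[\nu_i]$ and is bounded by Farey neighbors $x,y$. Let $z$ be the common neighbor of $x,y$ inside the interval. Then $i(\nu_i,z)=i(\nu_i,x)+i(\nu_i,y)$, and both summands are positive. Working on the torus, we conclude that $|\tr x|$ and $|\tr y|$ tend to infinity, and that $|\tr z|\geq\max(|\tr x|,|\tr y|)$ for large $n$. The next slope $v$, between $x$ and $z$, satisfies $\tr v=\tr x\tr z-\tr y$, so $|\tr v|\geq|\tr z|$. By induction, every slope in the interval has trace of modulus at least $\min(|\tr x|,|\tr y|)$. This contradicts the bound on $\alpha_n$.

Let $\lambda$ consist of the cores of the annuli of $P$, the laminations $\tau_i$ that are boundary points, and one good slope on each remaining $S_i$, all with positive measures. The boundary of an essential disk, annulus or M\"obius band either crosses an annulus of $P$ essentially or contains one of the finitely many bad slopes. Each bad slope crosses $\lambda$. Hence $\lambda$ is doubly incompressible. But each component of $\lambda$ either lies in a surface whose group fixes a point or is the support of some $\nu_i$. In both cases its lifted leaves have bounded image under any equivariant map to the tree. So no component is realized, contrary to Theorem \ref{lecuire}.
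\end{proof}

\begin{lem}\label{ends}
Suppose $\tau^n\to\tau\in D$ and $q(\tau^n)\to\rho$, and let $(N,Q)$ be the relative core of $\rho$. The sides of $(N,P_N)$ of complexity one can be labeled $S'_1,\dots,S'_d$ so that the following hold.
\begin{enumerate}
\item[(i)] If $\tau_i$ is rational, then $S'_i$ contains exactly one annulus of $Q-P_N$, and its core is homotopic to $\tau_i$.
\item[(ii)] Otherwise $S'_i$ is a free side of $(N,Q)$, and the marking restricted to $S_i$ is homotopic to an orientation-preserving homeomorphism $S_i\to S'_i$ that takes $\tau_i$ to the end invariant.
\end{enumerate}
Suppose in addition that each rational $\tau_i$ has length tending to zero in $\tau^n_i$. Then the pairs of pants obtained by cutting $\partial_0M$ along these slopes are carried in the same way, by orientation-preserving homeomorphisms, to distinct free sides of $(N,Q)$.
\end{lem}

\begin{proof}
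We first treat the surfaces $Y$ on which the conformal structures converge, by the classical argument of Bers \cite{Bers}. These are the $S_i$ with $\tau_i$ interior and, under the additional hypothesis, the pairs of pants. Normalize the Fuchsian groups of the conformal boundary so that their restrictions to $\pi_1(Y)$ converge to a lattice. Let $f_n$ be the equivariant univalent maps from the upper half plane to the corresponding components of the domains of discontinuity.

The $f_n$ omit the loxodromic fixed points, which converge, so a subsequence has a limit $f$. By equivariance $f$ is nonconstant and hence univalent. By Hurwitz's theorem it omits the loxodromic fixed points of $\rho$, so its image lies in the domain of discontinuity. Let $f'$ be the corresponding map for a surface $Y'$, and suppose $\rho(g)f(z)=f'(z')$. Then $q(\tau^n)(g)f_n(z_n)=f_n'(z')$ for some $z_n\to z$. Compact parts of the limiting surfaces embed disjointly in the conformal boundary of $q(\tau^n)$ for large $n$, so $Y=Y'$ and $g\in\pi_1(Y)$. Thus the limiting surfaces embed conformally and disjointly in the conformal boundary of $\rho$. Their punctures correspond to parabolics, so each image is a whole component.

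Next let $\tau_i$ be irrational. By \cite[Theorem 1.1]{BBCM2}, if the top end invariants of a convergent sequence of Kleinian surface groups tend to a filling lamination, then this is the top ending lamination of the limit. We apply this to the restrictions to $\pi_1(S_i)$. Since $\rho$ has infinite covolume, the covering theorem \cite{C} shows that the resulting degenerate end finitely covers an end of $\rho$. That end faces a side $S_i'$ of complexity one, and a covering between surfaces of complexity one is a homeomorphism. If $S'_i=S'_j$ for $i\neq j$, then every slope of $S_i$ is homotopic to a slope of $S_j$, contrary to Lemma \ref{bad}.

Finally, a rational $\tau_i$ is good and parabolic, so it is homotopic to the core of an annulus of $Q-P_N$. By Lemma \ref{bad} different indices give different annuli. A side of complexity one contains at most one such annulus.

We have assigned $d$ distinct sides of complexity one, and $(N,P_N)$ has exactly $d$ of them.
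\end{proof}

\begin{lem}\label{continuous}
The map $q$ extends to a continuous, proper map $\bar q:D\to AH(M,P)$.
\end{lem}

\begin{proof}
Fix $\tau\in D$, and let $C$ be the set of limits of sequences $q(\tau^n)$ with $\tau^n\to\tau$. Choose a nested basis of compact neighborhoods $U_k\subset D$ of $\tau$ with $U_k\cap\T$ connected. By Lemma \ref{compact} the closures of the sets $q(U_k\cap\T)$ are compact. They are connected, so their intersection $C$ is nonempty and connected.

By the ending lamination theorem \cite{BCM}, a representation is determined by the oriented, marked homeomorphism type of its relative core and by its end invariants. There are countably many such types, and countably many isotopy classes of homeomorphisms $S_i\to S'_i$. So Lemma \ref{ends} shows that $C$ is countable. A countable connected metric space is a point, and $q$ extends continuously.

If a sequence in $D$ converges to a point of $\overline{\T}-D$ and its image converges, then the same is true of a nearby sequence in $\T$. Lemma \ref{compact} rules this out, so $\bar q$ is proper.
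\end{proof}

To identify $\bar q(\tau)$ we use a form of Waldhausen's theorem.

\begin{lem}\label{wald}
Let $h:(M_1,P_1)\to(M_2,P_2)$ be a pared homotopy equivalence. Suppose that there is a bijection $S\mapsto S'$ between the free sides such that $h|_S$ is homotopic in $M_2$ to a homeomorphism $S\to S'$. Then $h$ is homotopic to a pared homeomorphism extending these homeomorphisms.
\end{lem}

\begin{proof}
Homotope $h$ to agree with the given homeomorphisms on the free sides, and to be a homeomorphism on the tori. The two boundary curves of an annulus of $P_1$ go to distinct curves of $\partial P_2$ that are homotopic in $M_2$, and so to the two boundary curves of the corresponding annulus. By the pared condition, we can homotope $h$ on each annulus, relative to its boundary, to a homeomorphism onto that annulus of $P_2$. Now $h$ is a homeomorphism on $\partial M_1$. It is therefore homotopic to a homeomorphism relative to the boundary \cite[Theorem 13.6]{Hem}.
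\end{proof}

\begin{lem}\label{identify}
For $\tau\in D$, let $P_\tau$ be the union of $P$ with annuli around the rational $\tau_i$. The relative core of $\bar q(\tau)$ has the oriented, marked homeomorphism type of $(M,P_\tau)$, and the other $\tau_i$ are its end invariants.
\end{lem}

\begin{proof}
By Lemma \ref{continuous} we may approach $\tau$ along a sequence in which the rational $\tau_i$ have length tending to zero. By Lemma \ref{ends}, the marking is a pared homotopy equivalence $(M,P_\tau)\to(N,Q)$ that carries the free sides to distinct free sides by orientation-preserving homeomorphisms. Every side of $(N,Q)$ occurs, because $\chi(\partial M)=\chi(\partial N)$. Now apply Lemma \ref{wald}.
\end{proof}

Limits with prescribed end invariants were first constructed in this generality by Ohshika \cite{Oh}. The last lemma we need is an analogue of the result of \cite{ACM} that components of the interior do not accumulate.

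\begin{lem}\label{finite}
A compact set $K\subset AH(M,P)$ meets only finitely many components of $MP(M,P)$.
\end{lem}

\begin{proof}
To a component, associate the list of conjugacy classes in $G$ of the groups of its free sides, together with their peripheral classes. By Lemma \ref{wald}, at most two components have the same list. The lists have bounded length. A given subgroup has finitely many possible peripheral structures, since peripheral classes are among its cusps. So it suffices to show that finitely many conjugacy classes of subgroups occur for the components that meet $K$.

A geometrically finite group has finitely many conjugacy classes of surface subgroups of a given type whose parabolics are exactly the peripheral elements \cite[Corollary 8.8.6]{Th}. Applied to one point of $MP(M,P)$, this accounts for the sides with no slope homotopic into $P$. It also shows that there are finitely many conjugacy classes of \emph{pants groups}, meaning groups of $\pi_1$-injective pairs of pants whose boundary curves are homotopic into $P$.

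Let $S$ be a side with a slope $r$ homotopic into $P$. After conjugating, $r$ lies in the group $H$ of a component of $P$. Let $\Gamma,\Gamma'\subset\pi_1(S)$ be the two pants groups adjacent along $r$. For a four-holed sphere they generate $\pi_1(S)$. For a one-holed torus, $\pi_1(S)=\langle\Gamma,e\rangle$ with $e\Gamma e^{-1}=\Gamma'$, and $\Gamma$ has finite index in its normalizer. In either case the pair $(\Gamma,\Gamma')$ leaves finitely many possibilities for $\pi_1(S)$.

There are finitely many $H$-conjugacy classes of pants groups with a boundary element in $H$. We may therefore fix $\Gamma$ and $r$, and assume that $\Gamma'=h\Gamma''h^{-1}$ with $\Gamma''$ fixed and $h\in H/\langle r\rangle$. If $H$ is cyclic we are done.

Let $H$ have rank two, and normalize each $\rho\in K$ so that $\rho(r)=T_1$. The limit sets of $\rho(\Gamma)$ and $\rho(\Gamma'')$ are horizontal lines a bounded distance apart, and the lattices $\rho(H)$ form a compact family. Suppose $S$ is a free side for $\rho$. The component of the domain of discontinuity that covers $S$ is connected and accumulates on the lines of both $\rho(\Gamma)$ and $\rho(\Gamma')$. So no $\rho(H)$-translate of the first line lies strictly between these two lines. This bounds the imaginary part of the translation $\rho(h)$, which leaves finitely many $h\in H/\langle r\rangle$.
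\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Each component of $MP(M,P)$ gives a continuous, proper map $\bar q:D\to AH(M,P)$ onto its closure. By Lemma \ref{identify}, any point of the image determines the oriented, marked homeomorphism type of the component. Hence the closures are disjoint.

If $\bar q(\tau)=\bar q(\tau')$, the same lemma gives an orientation-preserving pared homeomorphism that is homotopic to the identity and carries $\tau$ to $\tau'$. Since the free sides are incompressible, it is isotopic to the identity (see \cite{CM}), and $\tau=\tau'$. Thus $\bar q$ is a closed embedding.

Let $\rho\in AH(M,P)$ have core $(N,Q)$. Each side of $(N,P_N)$ of complexity one carries a conformal structure, an ending lamination, or an additional cusp, which is a good slope. These data define a point $\tau$ of the set $D$ belonging to $(N,P_N)$. By Lemma \ref{identify} and the ending lamination theorem, $\rho=\bar q(\tau)$. So the closures cover $AH(M,P)$.

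Since $AH(M,P)$ is locally compact, Lemma \ref{finite} shows that the closures form a locally finite family. Each is therefore open. Lemma \ref{bad} gives the stated description of $D$.
\end{proof}

Each $D$ is a product of surfaces with boundary, so it is a manifold with boundary and is locally connected. The same is true of the closure of the Riley slice. Together with Theorem \ref{failure}, this proves Theorem \ref{main}.

\medskip
\textit{Remark.} Each of (a) and (b) forces $d\geq2$. Thus every relative deformation space of complex dimension one is a surface with boundary.

\footnotesize
\begin{thebibliography}{99}

\bibitem{ASWY} H. Akiyoshi, M. Sakuma, M. Wada and Y. Yamashita, \emph{Punctured torus groups and 2-bridge knot groups I}, Lecture Notes in Math. 1909, Springer, 2007.

\bibitem{AC} J. Anderson and R. Canary, Algebraic limits of Kleinian groups which rearrange the pages of a book, \emph{Invent. Math.} 126 (1996).

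\bibitem{ACM} J. Anderson, R. Canary and D. McCullough, The topology of deformation spaces of Kleinian groups, \emph{Ann. of Math.} 152 (2000).

\bibitem{Bers} L. Bers, On boundaries of Teichm\"uller spaces and on Kleinian groups I, \emph{Ann. of Math.} 91 (1970).

\bibitem{BP} M. Boileau and J. Porti, \emph{Geometrization of 3-orbifolds of cyclic type}, Ast\'erisque 272, 2001.

\bibitem{BO} F. Bonahon and J.-P. Otal, Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension 3, \emph{Ann. of Math.} 160 (2004).

\bibitem{Bow} B. Bowditch, Markoff triples and quasifuchsian groups, \emph{Proc. London Math. Soc.} 77 (1998).

\bibitem{Brock} J. Brock, Continuity of Thurston's length function, \emph{Geom. Funct. Anal.} 10 (2000).

\bibitem{BBCM1} J. Brock, K. Bromberg, R. Canary and Y. Minsky, Local topology in deformation spaces of hyperbolic 3-manifolds, \emph{Geom. Topol.} 15 (2011).

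\bibitem{BBCM2} J. Brock, K. Bromberg, R. Canary and Y. Minsky, Convergence properties of end invariants, \emph{Geom. Topol.} 17 (2013).

\bibitem{BCM} J. Brock, R. Canary and Y. Minsky, The classification of Kleinian surface groups II: the ending lamination conjecture, \emph{Ann. of Math.} 176 (2012).

\bibitem{B} K. Bromberg, The space of Kleinian punctured torus groups is not locally connected, \emph{Duke Math. J.} 156 (2011); arXiv:0901.4306.

\bibitem{BH} K. Bromberg and J. Holt, Self-bumping of deformation spaces of hyperbolic 3-manifolds, \emph{J. Differential Geom.} 57 (2001).

\bibitem{C} R. Canary, A covering theorem for hyperbolic 3-manifolds and its applications, \emph{Topology} 35 (1996).

\bibitem{CM} R. Canary and D. McCullough, \emph{Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups}, Mem. Amer. Math. Soc. 172, 2004.

\bibitem{CS} Y.-E. Choi and C. Series, Lengths are coordinates for convex structures, \emph{J. Differential Geom.} 73 (2006).

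\bibitem{Hem} J. Hempel, \emph{3-manifolds}, Ann. of Math. Studies 86, Princeton, 1976.

\bibitem{Jaco} W. Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional Conference Series 43, Amer. Math. Soc., 1980.

\bibitem{Joh} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem{Jor} T. J\o rgensen, On discrete groups of M\"obius transformations, \emph{Amer. J. Math.} 98 (1976).

\bibitem{Kap} M. Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Progress in Math. 183, Birkh\"auser, 2001.

\bibitem{KS} L. Keen and C. Series, Pleating coordinates for the Maskit embedding of the Teichm\"uller space of punctured tori, \emph{Topology} 32 (1993).

\bibitem{L1} C. Lecuire, Plissage des vari\'et\'es hyperboliques de dimension 3, \emph{Invent. Math.} 164 (2006).

\bibitem{L2} C. Lecuire, An extension of the Masur domain, in \emph{Spaces of Kleinian groups}, London Math. Soc. Lecture Note Ser. 329, 2006; arXiv:1901.03503.

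\bibitem{Mag1} A. Magid, Examples of relative deformation spaces that are not locally connected, \emph{Math. Ann.} 344 (2009); arXiv:0804.2073.

\bibitem{Mag2} A. Magid, Deformation spaces of Kleinian surface groups are not locally connected, \emph{Geom. Topol.} 16 (2012).

\bibitem{McM} C. McMullen, Complex earthquakes and Teichm\"uller theory, \emph{J. Amer. Math. Soc.} 11 (1998).

\bibitem{Min} Y. Minsky, The classification of punctured-torus groups, \emph{Ann. of Math.} 149 (1999).

\bibitem{MS} J. Morgan and P. Shalen, Valuations, trees, and degenerations of hyperbolic structures I, \emph{Ann. of Math.} 120 (1984).

\bibitem{Myers} R. Myers, Excellent 1-manifolds in compact 3-manifolds, \emph{Topology Appl.} 49 (1993).

\bibitem{Oh} K. Ohshika, Ending laminations and boundaries for deformation spaces of Kleinian groups, \emph{J. London Math. Soc.} 42 (1990).

\bibitem{OM} K. Ohshika and H. Miyachi, Uniform models for the closure of the Riley slice, in \emph{In the tradition of Ahlfors--Bers V}, Contemp. Math. 510, 2010.

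\bibitem{Sk} R. Skora, Splittings of surfaces, \emph{J. Amer. Math. Soc.} 9 (1996).

\bibitem{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes; Collected Works, vol. IV, Amer. Math. Soc., 2022.

\end{thebibliography}

\end{document}
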